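\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\newtheorem*{thmstar}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\head}[1]{\medskip\noindent\underline{#1}\par\nobreak\noindent}

\begin{document}

\title[Oseen's vortex at arbitrary circulation]{Convergence to Oseen's vortex at arbitrary circulation for planar viscous flows with obstacles, rough densities and vacuum}
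\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gallay and Wayne proved that a viscous flow in the whole plane with integrable vorticity converges to Oseen's vortex. In exterior domains, Iftimie, Karch and Lacave and Gallay and Maekawa obtained this behavior when the circulation at infinity is small, and left the general case open. In this paper we remove the smallness assumption. We show that Oseen's vortex attracts all its finite-energy perturbations, for \emph{any circulation and any compact obstacle}, and at the rate of the heat equation if the perturbation lies in $L^q$ with $1<q<2$. The fluid may be inhomogeneous, with a merely bounded density, vacuum bubbles and a density-dependent viscosity. We also justify the small-obstacle limit of Iftimie, Lopes Filho and Nussenzveig Lopes at arbitrary circulation. The proofs combine a scale-invariant energy bound with a duality argument modeled on the uniqueness proof of Prange and Tan.
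\end{abstract}
\maketitle

\section{Introduction}

Let $\cO\subset\R^2$ be a compact set, possibly empty. We study the inhomogeneous incompressible Navier--Stokes equations in $\Omega=\R^2\setminus\cO$,
\begin{equation}\label{INS}\tag{INS}
\left\{\begin{aligned}
&\partial_t\rho+\nabla\cdot(\rho u)=0,\\
&\partial_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\nabla P=\nabla\cdot(2\mu(\rho)Du),\\
&\nabla\cdot u=0,\qquad u|_{\partial\Omega}=0,\qquad (\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{aligned}\right.
\end{equation}
Here $Du$ is the symmetric gradient, and $\mu$ is a positive continuous function on $[0,\infty)$ with $\mu(1)=1$. We extend $u$ by $0$ and $\rho$ by $1$ on $\cO$. The classical Navier--Stokes system is the case $\rho\equiv1$.

We consider flows with circulation $\alpha\in\R$ at infinity, which have infinite energy unless $\alpha=0$. The model is Oseen's vortex $\alpha\Theta$, where
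\[
H(x)=\frac{x^\perp}{2\pi|x|^2},\qquad \Theta(t,x)=\big(1-e^{-|x|^2/4t}\big)H(x),\qquad \curl\Theta=G:=\frac{e^{-|x|^2/4t}}{4\pi t}.
\]
The following question goes back to \cite{IKL,GM}; see also the survey \cite{Ga}.
\begin{quote}
Suppose that $u_0-\alpha H$ is square integrable near infinity. Does $u(t)$ approach $\alpha\Theta(t)$ as $t\to\infty$, however large $\alpha$ is? Does the energy of the difference at least stay bounded?
\end{quote}
Theorem \ref{thmA} answers both parts affirmatively.

\subsection{A short review of known results}\mbox{}

\head{Homogeneous fluids in the whole plane}
Giga and Kambe \cite{GK} and Carpio \cite{Ca} proved convergence to Oseen's vortex under smallness assumptions. Gallay and Wayne \cite{GW} proved it for every integrable initial vorticity. The theory extends to measures: existence is in \cite{GMO}, and uniqueness is due to Gallagher and Gallay. We shall use the following statement.

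\begin{thmstar}[\cite{GG}]
Let $\omega_0$ be a finite measure on $\R^2$. The equation $\partial_t\omega+v\cdot\nabla\omega=\Delta\omega$, $v=H*\omega$, has exactly one solution $\omega\in C((0,\infty);L^1\cap L^\infty)$ that is bounded in $L^1$ and converges weakly-$*$ to $\omega_0$ as $t\to0$. If $\omega_0=\alpha\delta_0$, then $v=\alpha\Theta$.
\end{thmstar}

These results rest on an $L^1$ bound for the vorticity. Such a bound is not available at a no-slip wall, across a density jump, or for a perturbation that is only in $L^2$.

\head{Homogeneous fluids around an obstacle}
Iftimie, Karch and Lacave \cite{IKL} proved convergence in $L^p$, $p>2$, for finite-energy perturbations and small $|\alpha|$. Gallay and Maekawa \cite{GM} obtained the rate $t^{1/2-1/q}$ in $L^2$ for perturbations in $L^2\cap L^q$, again for small $|\alpha|$. For arbitrary $\alpha$ they showed that the energy of the perturbation is $O(\ln t)$. Related results with a small infinite-energy part are \cite{Ma} and, for a moving disk, \cite{FH}.

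A companion problem is to shrink the obstacle to a point while fixing the circulation $\gamma$ around it. Iftimie, Lopes Filho and Nussenzveig Lopes \cite{ILL} showed that the limit flow starts with a point vortex $\gamma\delta_0$, provided $|\gamma|$ is small.

\head{Inhomogeneous fluids}
Finite-energy weak solutions were constructed by Lions \cite{Li}. For constant viscosity, regularity and uniqueness with vacuum were obtained by Danchin and Mucha \cite{DM} on the torus and in bounded domains, and by Prange and Tan \cite{PT} in the whole space. Later work includes \cite{HSWZ1,HSWZ2,Sk,Vi}. All these papers deal with finite energy. For $\alpha\ne0$, Rodrigues \cite{Ro} proved that Oseen's vortex is stable under small, smooth, localized perturbations of the density and vorticity. We know of no large-data asymptotic result for \eqref{INS} with $\alpha\neq0$.

\subsection{Main results}
Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Given a smooth function $\Gamma$ on $[0,\infty)$, constant near $0$ and near $\infty$, define the divergence-free fields
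\[
b(x)=\Gamma(|x|)H(x),\qquad U_L(x)=\chi(|x|/L)\,b(x)\quad(L>0).
\]
We call the data \emph{admissible at scale $\eps$ with constant $K$} if, with $w_0:=u_0-U_\eps$,
\begin{equation}\label{data}\tag{Data}
\cO\subset B_\eps,\quad 0\le\rho_0\le K,\quad \|\rho_0-1\|_2\le K\eps,\quad |\Gamma|+r|\Gamma'|\le K,\quad \|w_0\|_2\le K.
\end{equation}
No smallness is involved, and density patches and vacuum bubbles of finite area are allowed. The scaling $(\rho,u)\mapsto(\rho,\lambda u)(\lambda^2t,\lambda x)$ replaces $\eps$ by $\eps/\lambda$ and preserves $K$.

Let $\cV$ be the closure in $H^1(\R^2)$ of the divergence-free fields in $C_c^\infty(\Omega)$. It contains every divergence-free $H^1$ field that vanishes on $B_\eps$.

\begin{defi}\label{def}
A pair $(\rho,u)$ is a \emph{weak solution} of \eqref{INS} if the following hold.
\begin{enumerate}
\item The density $\rho\in C([0,\infty);L^1_{\rm loc})$ solves the continuity equation in $\R^2$ with datum $\rho_0$. It satisfies $0\le\rho\le K$ and $\|\rho(t)-1\|_2\le\|\rho_0-1\|_2$.\footnote{These two bounds follow from the transport equation, by \cite{DL}.}
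\item $u-U_\eps\in L^2_{\rm loc}([0,\infty);\cV)$ and $\sqrt\rho\,(u-U_\eps)\in L^\infty_{\rm loc}([0,\infty);L^2)$.
\item There is a set $\cT\subset[0,\infty)$ of full measure, containing $0$, such that for all $t\in\cT$ and $\psi\in\cV$
\begin{equation}\label{mom}
\int\big(\rho u(t)-\rho_0u_0\big)\cdot\psi=\int_0^t\!\!\int\big(\rho u\otimes u-2\mu(\rho)Du\big):\nabla\psi .
\end{equation}
\end{enumerate}
It is a \emph{Leray solution} if in addition, for $U=U_\eps$ and all $s<t$ in $\cT$,
\begin{equation}\label{en}
\Big[\frac12\int\rho|u-U|^2\Big]_s^t+\int_s^t\!\!\int2\mu(\rho)Du:D(u-U)\le-\int_s^t\!\!\int\rho(\partial_tU+u\cdot\nabla U)\cdot(u-U).
\end{equation}
\end{defi}

We may assume $u(t)-U_\eps\in\cV$ for $t\in\cT\setminus\{0\}$. Limits in time are taken along $\cT$. In the first two theorems $\Gamma\equiv\alpha$, and we rescale so that $\eps=1$.

\begin{thma}[global attraction]\label{thmA}
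Let $\alpha\in\R$, let $\rho_0\ge0$ be bounded with $\rho_0-1\in L^2$, and let $u_0=\alpha\chi(|x|)H+w_0$ with $w_0\in L^2$. Then every Leray solution satisfies
\[
\|\sqrt\rho\,(u-\alpha\Theta)(t)\|_2^2+\int_t^{2t}\|\nabla(u-\alpha\Theta)\|_2^2\,ds\longrightarrow0\qquad\text{as }t\to\infty.
\]
\end{thma}

\begin{thma}[rate of convergence]\label{thmB}
Assume in addition that $\mu$ is locally Lipschitz and that $w_0\in L^q$ for some $q\in(1,2)$. Then the quantity in Theorem \ref{thmA} is $O(t^{-2\beta})$, where $\beta=\frac1q-\frac12$.
\end{thma}

\begin{thma}[small-obstacle limit]\label{thmC}
Let $\eps_n\to0$. Let $(\rho^n,u^n)$ be Leray solutions in domains $\R^2\setminus\cO_n$, with data admissible at scale $\eps_n$ for the same $K$ and $\Gamma$. Assume that $u_0^n-U_{\eps_n}\rightharpoonup w_0$ weakly in $L^2$ and that $\omega_0:=\curl(b+w_0)$ is a finite measure. Then $u^n$ converges in $L^2_{\rm loc}((0,\infty)\times\R^2)$ to the Navier--Stokes flow in the plane with initial vorticity $\omega_0$.
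\end{thma}

For homogeneous fluids we obtain the conclusions of \cite{IKL,GM} with no restriction on $\alpha$.

\begin{cora}[classical exterior flows]\label{corD}
Let $\rho\equiv1$, and let $\Omega$ be $\R^2$ or a smooth exterior domain. For every $\alpha\in\R$ and $w_0\in L^2_\sigma(\Omega)$, the solution issued from $\alpha\chi(|x|)H+w_0$ satisfies, for all $p\in[2,\infty)$,
\[
t^{\frac12-\frac1p}\|(u-\alpha\Theta)(t)\|_p+t^{\frac12}\|\nabla(u-\alpha\Theta)(t)\|_2\longrightarrow0 .
\]
If $w_0\in L^q$ with $1<q<2$, this quantity is $O(t^{\frac12-\frac1q})$.
\end{cora}

\subsection{Comments on the main results}\mbox{}

\head{The class of solutions}
In the setting of Corollary \ref{corD} there is a unique global solution, which is regular for $t>0$ and satisfies \eqref{en} with equality; see \cite{GM}. For variable density, our theorems are statements about all Leray solutions. We do not redo the existence theory of \cite{Li} in the presence of circulation, and no proof below depends on it.

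If $\rho$ is bounded from below, \eqref{en} holds automatically between almost all positive times (Lemma \ref{l.eq}). After a shift in time, Theorem \ref{thmA} then applies to \emph{every weak solution}. With vacuum, \eqref{en} is an assumption. However, the proof of Theorem \ref{thmA} is uniform over all Leray solutions with given $u_0$, $K$ and $\mu$. Its conclusion therefore also holds for solutions with vacuum that are limits of Leray solutions with densities $\max(\rho_0,1/j)$.

\head{The data of the small-obstacle problem}
In \cite{ILL} one has $\rho\equiv1$, and the obstacle is $\eps\cO$. The initial velocity is tangent to the boundary, has circulation $\gamma$ around it, and has a fixed vorticity $\tilde\omega_0\in C_c^\infty(\R^2\setminus\{0\})$. Such a field is the sum of two terms. One is a rescaled harmonic field, which differs from $\gamma\chi(|x|/\eps)H$ by a rescaled $L^2$ function. The other differs from $H*\tilde\omega_0$ by $o(1)$ in $L^2$. Hence Theorem \ref{thmC} applies for every $\gamma$, with $\Gamma(0)=\gamma$, $\Gamma(\infty)=\gamma+\int\tilde\omega_0$ and $\omega_0=\gamma\delta_0+\tilde\omega_0$.

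\subsection{Difficulties and strategy of the proofs}
We follow the rescaling method of \cite{GK,Ca}. At large scales the obstacle and the inhomogeneity disappear, and one wants to identify the limit flow. There are two obstructions.

\head{The energy could grow}
The logarithmic estimate of \cite{GM} does not give compactness. We turn it into a uniform bound. If the energy of the perturbation reaches a large record value $M^2$, it must have been of that order during about $M^2$ dyadic time intervals. On one of them the dissipation is $O(1)$, so the energy sits at very low frequencies. The momentum equation excludes this, by an estimate in the spirit of Fourier splitting \cite{Sc,Wi}. Scale-invariant bounds for large data also appear in the construction of self-similar profiles in \cite{AGKR}.

\head{The limit vorticity is not known to be integrable}
So \cite{GG} does not apply directly. Here we borrow the key idea of \cite[Section 4]{PT}. To prove uniqueness with rough densities, Prange and Tan bound a difference by $\sqrt t$ in a negative Sobolev norm. They pair it with the solution of a backward parabolic problem, whose second derivatives are controlled by the viscous dissipation of the drift alone.

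In our problem $v(t)-v(0)$ is $O(\sqrt t)$ in $\dot H^{-1}$, but the dissipation diverges logarithmically at $t=0$. By the maximum principle, the dual solution depends \emph{linearly} on the dissipation, not exponentially. This is just enough to give an $L^1$ bound on the vorticity. To handle vacuum we use a frequency-localized form of the interpolation inequality in \cite[Appendix A]{PT}.

\subsection{Notation}
We write $B_R$ for the open ball of radius $R$ centered at $0$, $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, and $\jb t=1+t$. The operator $\Pi_k$ is the orthogonal projection in $L^2$ onto divergence-free fields with Fourier support in $\{|\xi|\le k\}$. The space $\cD_0$ consists of the divergence-free fields in $C_c^\infty(\R^2\setminus\{0\})$. In Sections \ref{s2} and \ref{s4}, constants $c,C>0$ depend only on $K$ and $\mu$.

\subsection{Plan of the paper}
Section \ref{s2} contains the uniform energy bound. Section \ref{s3} contains the duality argument and the proof of Theorem \ref{thmC}. Theorem \ref{thmA} is proved in Section \ref{s4}, Theorem \ref{thmB} in Section \ref{s5} and Corollary \ref{corD} in Section \ref{s6}. Auxiliary lemmas are collected in Appendix \ref{app}.

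\section{Proof of the uniform energy bound}\label{s2}

Let $(\rho,u)$ be a Leray solution with data satisfying \eqref{data}. By scaling we take $\eps=1$. Set
\[
w(t)=u(t)-U_{\sqrt{\jb t}},\qquad a(t)=\|\sqrt\rho\,w(t)\|_2,\qquad M(t)=2+\sup_{s\in\cT,\ s\le t}a(s).
\]
Since $|b|\le C|x|^{-1}$ and $|\nabla b|\le C|x|^{-2}$, we have for $0<\ell\le L$
\begin{equation}\label{UL}
\begin{gathered}
\|U_L\|_\infty+\|U_L\|_4^2+\|\nabla U_L\|_2\le CL^{-1},\qquad\|\nabla U_L\|_\infty\le CL^{-2},\\
\|U_L-U_\ell\|_2^2\le C\big(1+\ln(L/\ell)\big),\qquad\|U_L-U_\ell\|_1\le CL .
\end{gathered}
\end{equation}

\subsection{The logarithmic estimate}
The first proposition is the analog for \eqref{INS} of the estimate in \cite{GM}.

\begin{prop}[logarithmic energy estimate]\label{p.log}
For $s\le t$ in $\cT$,
\begin{equation}\label{log}
a(t)^2+\int_s^t\|\nabla u\|_2^2\le C\Big(a(s)^2+1+\ln\frac{\jb t}{\jb s}\Big).
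\end{equation}
\end{prop}

\begin{proof}
Let $L=\sqrt{\jb t}$ and $E=\|\sqrt\rho\,(u-U_L)\|_2^2$. By Lemma \ref{l.ref}, \eqref{en} holds for the time-independent field $U=U_L$. Write $u\cdot\nabla U=(u-U)\cdot\nabla U+U\cdot\nabla U$. Using \eqref{UL} and $2\|Du\|_2^2=\|\nabla u\|_2^2$, we get for $\sigma\in[s,t]\cap\cT$
\[
E(\sigma)+c\int_s^\sigma\|\nabla u\|_2^2\le E(s)+\frac C{L^2}\int_s^\sigma(E+1).
\]
As $t-s\le L^2$, Gronwall's lemma bounds the left-hand side by $C(E(s)+1)$. Finally $E(t)=a(t)^2$, and $E(s)\le2a(s)^2+C(1+\ln(\jb t/\jb s))$ by \eqref{UL}.
\end{proof}

Taking $s=0$ in \eqref{log} gives the first bound below. Applying \eqref{log} on dyadic intervals for $\jb s$, with the Cauchy--Schwarz inequality, gives the second:
\begin{equation}\label{log2}
M(t)^2+\int_0^t\|\nabla w\|_2^2\le C\ln(2+t),\qquad\int_0^t\|\nabla u\|_2\le CM(t)\sqrt{\jb t}.
\end{equation}

\subsection{Low frequencies}

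\begin{prop}[low-frequency estimate]\label{p.low}
Let $t\in\cT$, $t\ge1$, $\kappa\in(0,1]$, $k=\kappa/\sqrt{\jb t}$ and $M=M(t)$. Then
\begin{equation}\label{low}
\|\Pi_k(\rho w)(t)\|_2\le\|\Pi_kw_0\|_2+C\big(\kappa M+\kappa^2M^2+t^{-1/8}\big).
\end{equation}
\end{prop}

\begin{proof}
Let $\psi=\Pi_k\psi$ with $\|\psi\|_2=1$. By Bernstein's inequality,
\[
\|\psi\|_4^2+\|\psi\|_\infty+\|\nabla\psi\|_2\le Ck,\qquad\|\nabla\psi\|_\infty\le Ck^2 .
\]
Write $\psi=\nabla^\perp\zeta$ with $\zeta(0)=0$, and set $\psi_1=\nabla^\perp((1-\chi(|x|))\zeta)$. This field is supported in $\overline B_2$, equals $\psi$ on $B_1$, and satisfies $\|\psi_1\|_{W^{1,\infty}}\le Ck$. We use $\psi-\psi_1\in\cV$ in \eqref{mom}.

\head{Step 1: the flux.}
Let $F=\rho u\otimes u-2\mu Du$. At time $s$ we have $|F|\le C(\rho|w|^2+|U_{\sqrt{\jb s}}|^2+|\nabla u|)$. By \eqref{UL} and \eqref{log2},
\[
\Big|\int_0^t\!\!\int F:\nabla\psi\Big|\le C\int_0^t\big(k^2M^2+k\jb s^{-1/2}+k\|\nabla u\|_2\big)ds\le C(\kappa^2M^2+\kappa M).
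\]
For the term with $\psi_1$, the Gagliardo--Nirenberg inequality and Lemma \ref{l.int} give
\[
\|w\|_{L^2(B_2)}^2\le C\|w\|_8^2\le C\big(M^{1/2}\|\nabla w\|_2^{3/2}+\|\nabla w\|_2^2\big).
\]
By \eqref{log2} and H\"older's inequality, the integral of this over $(0,t)$ is at most $Ct^{1/4}\ln(2+t)$. Since $U_{\sqrt{\jb s}}$ vanishes on $B_2$ for $s\ge3$, we obtain
\[
\Big|\int_0^t\!\!\int F:\nabla\psi_1\Big|\le Ck\big(t^{1/4}\ln(2+t)+M\sqrt{\jb t}\big)\le C(t^{-1/8}+\kappa M).
\]

\head{Step 2: the momentum.}
The contribution of $\psi_1$ to the left-hand side of \eqref{mom} is at most $CkM$. For that of $\psi$, write
\[
\rho u(t)-\rho_0u_0=\rho w(t)-w_0+(\rho(t)-1)U_{\sqrt{\jb t}}+(U_{\sqrt{\jb t}}-U_1)-(\rho_0-1)w_0-(\rho_0-1)U_1 .
\]
We estimate the last four terms in $L^2$, $L^1$, $L^1$ and $L^{4/3}$ respectively. Their integrals against $\psi$ are then bounded by $Ct^{-1/2}$, $C\kappa$, $Ck$ and $Ck^{1/2}$. Taking the supremum over $\psi$ gives \eqref{low}.
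\end{proof}

\subsection{Removal of the logarithm}

\begin{prop}[uniform bound]\label{p.unif}
We have $a(t)\le C$ for all $t\in\cT$. More generally, for data admissible at scale $\eps$, all $t\in\cT$ and $0\le s\le t$,
\begin{equation}\label{unif}
\big\|\sqrt\rho\,\big(u(t)-U_{\sqrt{\eps^2+t}}\big)\big\|_2\le C,\qquad\int_s^t\|\nabla u\|_2^2\le C\Big(1+\ln\frac{\eps^2+t}{\eps^2+s}\Big).
\end{equation}
\end{prop}

\begin{proof}
Fix $T_1>0$ and let $M=M(T_1)$, which is finite by \eqref{log2}. We show that $M$ cannot exceed a constant. Suppose that it is large, and pick $T\in\cT$ with $T\le T_1$ and $a(T)\ge M/2$. By \eqref{log2}, $\ln\jb T\ge cM^2$. For a small constant $c_1$, set
\[
n=c_1M^2\le\tfrac12\ln\jb T,\qquad I=\{t:\ e^{-n}\jb T\le\jb t\le\jb T\}.
\]
All times in $I$ are large, since $\jb t\ge e^n$ on $I$.

For $t\in I\cap\cT$, \eqref{log} gives $M^2/4\le C(a(t)^2+1+n)$. We fix $c_1$ so small that this implies
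\begin{equation}\label{lower}
a(t)\ge cM\qquad\text{for all }t\in I\cap\cT .
\end{equation}
By \eqref{log} and \eqref{UL} we also have $\int_I\|\nabla w\|_2^2\le CM^2$, while $\int_I dt/\jb t=c_1M^2$. So there is $t\in I\cap\cT$ with $\jb t\|\nabla w(t)\|_2^2\le C$.

At this time, Lemma \ref{l.int} and Proposition \ref{p.low} give, for every $\kappa\in(0,1]$,
\[
a(t)\le C\|w(t)\|_2\le C\big(1+\kappa M+\kappa^2M^2+\kappa^{-1}\big).
\]
The choice $\kappa=M^{-2/3}$ yields $a(t)\le CM^{2/3}$. Together with \eqref{lower}, this bounds $M$ independently of $T_1$. Estimate \eqref{unif} follows from \eqref{log} and scaling.
\end{proof}

\section{Proof of the small-obstacle limit, Theorem \ref{thmC}}\label{s3}

\subsection{Uniqueness without an integrable vorticity}

\begin{prop}[uniqueness in the scale-invariant energy class]\label{p.uniq}
Let $v_0\in L^1_{\rm loc}(\R^2)$ be such that $\omega_0=\curl v_0$ is a finite measure. Let $v$ be divergence free, with $v-U_1\in L^\infty_{\rm loc}((0,\infty);L^2)\cap L^2_{\rm loc}((0,\infty);H^1)$ and
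\begin{equation}\label{class}
\sup_{t>0}\int_t^{2t}\big(\|\nabla v\|_2^2+\|v\|_4^4\big)<\infty .
\end{equation}
Assume that for all divergence-free $\psi\in C_c^\infty(\R^2)$ and almost every $t>0$,
\begin{equation}\label{NS}
\int(v(t)-v_0)\cdot\psi=\int_0^t\!\!\int(v\otimes v-\nabla v):\nabla\psi .
\end{equation}
Then $v$ is the solution of \cite{GG} with initial vorticity $\omega_0$.
\end{prop}

\begin{proof}
In this proof $C$ depends only on the supremum in \eqref{class}. For positive times, $v-U_1$ is an energy-class solution of the Navier--Stokes equations perturbed by the smooth field $U_1$. By the classical two-dimensional theory (see \cite[Chapter 3]{MB}), $v-U_1\in C^1((0,\infty);H^m)$ for every $m$. In particular $\omega=\curl v$ is a smooth solution of $\partial_t\omega+v\cdot\nabla\omega=\Delta\omega$.

\head{Step 1: control in a negative norm.}
Summing \eqref{class} over dyadic intervals gives $\int_0^s(\|\nabla v\|_2+\|v\|_4^2)\le C\sqrt s$. Take $\psi=\nabla^\perp\zeta$ in \eqref{NS}. By density,
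\begin{equation}\label{neg}
\Big|\int\omega(s)\zeta-\int\zeta\,d\omega_0\Big|\le C\sqrt s\,\|\Delta\zeta\|_2\qquad\text{for all }s>0,\ \zeta\in H^2 .
\end{equation}

\head{Step 2: the backward problem.}
Fix $t>0$ and $\phi\in C_c^\infty(\R^2)$ with $|\phi|\le1$. Let $\zeta$ solve
\[
\partial_s\zeta+v\cdot\nabla\zeta+\Delta\zeta=0\quad\text{for }0<s<t,\qquad\zeta(t)=\phi .
\]
Then $\zeta\in C^1((0,t];H^m)$ for every $m$, and $|\zeta|\le1$ by the maximum principle. Multiply the equation by $\Delta\zeta$. Using $\nabla\cdot v=0$ and $\|\nabla\zeta\|_4^2\le C\|\zeta\|_\infty\|\Delta\zeta\|_2$, we find
\[
-\frac12\frac d{ds}\|\nabla\zeta\|_2^2+\|\Delta\zeta\|_2^2=\sum_{i,j}\int\partial_iv_j\,\partial_i\zeta\,\partial_j\zeta\le C\|\nabla v\|_2\|\Delta\zeta\|_2 .
\]
Therefore
\[
\int_s^t\|\Delta\zeta\|_2^2\le\|\nabla\phi\|_2^2+C\int_s^t\|\nabla v\|_2^2\le\|\nabla\phi\|_2^2+C\big(1+\ln(t/s)\big).
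\]
Divide by $\ln(t/s)$ and let $s\to0$. The term involving $\phi$ disappears, and we get
\begin{equation}\label{liminf}
\liminf_{s\to0}\ s\|\Delta\zeta(s)\|_2^2\le C,
\end{equation}
with $C$ independent of $t$ and $\phi$.

\head{Step 3: duality.}
The integral $\int\omega(s)\zeta(s)$ does not depend on $s$. By \eqref{neg} and \eqref{liminf},
\[
\Big|\int\omega(t)\phi\Big|\le|\omega_0|(\R^2)+C\liminf_{s\to0}\sqrt s\,\|\Delta\zeta(s)\|_2\le|\omega_0|(\R^2)+C .
\]
Hence $\omega(t)$ is bounded in $L^1$, uniformly in $t>0$. As $\omega$ solves an advection-diffusion equation with smooth bounded drift, it belongs to $C((0,\infty);L^1\cap L^\infty)$. By \eqref{neg}, it converges weakly-$*$ to $\omega_0$ as $t\to0$. Finally $v(t)\in L^4$, so $v=H*\omega$. The theorem of \cite{GG} now applies.
\end{proof}

\subsection{Passage to the limit}
We now prove Theorem \ref{thmC}. Since the limit will be identified uniquely, we may extract subsequences.

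\head{Step 1: compactness.}
Let $I$ be a compact interval in $(0,\infty)$. By \eqref{unif} and Lemma \ref{l.int}, $u^n-U_1$ is bounded in $L^2(I;H^1)$. Let $v-U_1$ be a weak limit, the same for all $I$. Since $\rho^n\to1$ in $L^\infty_tL^2_x$, \eqref{unif} gives
\[
\|v(t)-U_{\sqrt t}\|_2\le C\quad\text{for a.e. }t,\qquad\int_t^{2t}\|\nabla v\|_2^2\le C .
\]
Ladyzhenskaya's inequality and \eqref{UL} then yield \eqref{class}.

Let $\psi\in\cD_0$. It is an admissible test function for large $n$. The fields $U_L$ are bounded on its support uniformly in $L$, so the integrand in time on the right of \eqref{mom} is at most $C_\psi(1+\|\nabla u^n\|_2)$. Thus $\int\rho^nu^n\cdot\psi$ is bounded in $H^1(I)$. Moreover $(\rho^n-1)u^n\to0$ in $L^2(I;L^{4/3})$. By Lemma \ref{l.comp}, $u^n\to v$ in $L^2(I\times B_R)$ for every $R$.

\head{Step 2: the limit equation.}
The functions $\rho^n$ and $\mu(\rho^n)$ are bounded and tend to $1$ in measure. So we can pass to the limit in the flux in \eqref{mom} on each $I$. By \eqref{unif}, the contribution of $(0,\eta)$ is at most $C_\psi\sqrt{\eps_n^2+\eta}$ for $\eta\le1$. Also $\int\rho_0^nu_0^n\cdot\psi\to\int(b+w_0)\cdot\psi$. This proves \eqref{NS} with $v_0=b+w_0$, for all $\psi\in\cD_0$.

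For a general divergence-free $\psi\in C_c^\infty(\R^2)$, apply this to $\psi-\psi^{(j)}\in\cD_0$, where $\psi^{(j)}$ is given by Lemma \ref{l.cap}. We have $\psi^{(j)}\to0$ in $H^1$, with support in $B_1$. Moreover $v_0\in L^{3/2}_{\rm loc}$, and $v\otimes v-\nabla v\in L^1(0,t;L^2)$ by \eqref{class}. So \eqref{NS} holds for $\psi$, and Proposition \ref{p.uniq} identifies $v$. \qed

\section{Proof of the global attraction, Theorem \ref{thmA}}\label{s4}

From now on $\Gamma\equiv\alpha$ and $\eps=1$. Set
\[
V(t)=\alpha\Theta(1+t),\qquad Z=\chi(|x|)V,\qquad z=u-Z,\qquad e(t)=\|\sqrt\rho\,z(t)\|_2 .
\]
The explicit formula for $\Theta$ gives
\begin{equation}\label{Z}
\begin{gathered}
|Z|^2+|\nabla Z|\le\frac C{\jb t+|x|^2},\qquad|\partial_tZ|\le C\jb t^{-3/2},\\
\|Z-V\|_{H^2}+\jb t\,\|\partial_t(Z-V)\|_{H^1}\le C\jb t^{-1},\\
\|Z-U_{\sqrt{\jb t}}\|_2+\jb t^{-1/2}\|Z-U_{\sqrt{\jb t}}\|_1\le C .
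\end{gathered}
\end{equation}
In particular $e\le C$, by Proposition \ref{p.unif}. Since $\|Z-\alpha\Theta\|_{H^1}\le C/t$ for $t\ge1$, it suffices to prove Theorems \ref{thmA} and \ref{thmB} with $z$ in place of $u-\alpha\Theta$.

\subsection{Energy relative to the vortex}

\begin{prop}[relative energy inequality]\label{p.rel}
For $s<t$ in $\cT$,
\begin{equation}\label{rel}
e(t)^2+c\int_s^t\|\nabla z\|_2^2\le e(s)^2+C\int_s^th,
\end{equation}
where
\[
h(t)=\int\rho|\nabla Z||z|^2+\jb t^{-3/2}e(t)+\jb t^{-2}+\|(\mu(\rho)-1)\nabla Z\|_2^2 .
\]
\end{prop}

\begin{proof}
By Lemma \ref{l.ref} we may take $U=Z$ in \eqref{en}. The field $Z\cdot\nabla Z$ is a gradient, and $\partial_tV=\Delta V$. Hence $\int(Z\cdot\nabla Z)\cdot z=0$ and $\int(\partial_tV\cdot z+2DV:Dz)=0$. Apart from the dissipation $\int2\mu|Dz|^2$ and the term $\int\rho(z\cdot\nabla Z)\cdot z$, there remain
\[
\int(\rho-1)(\partial_tZ+Z\cdot\nabla Z)\cdot z+\int\partial_t(Z-V)\cdot z+2\int\big(D(Z-V)+(\mu-1)DZ\big):Dz .
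\]
By \eqref{Z}, this is bounded in absolute value by
\[
C\jb t^{-3/2}\|z\|_2+C\big(\jb t^{-1}+\|(\mu-1)\nabla Z\|_2\big)\|\nabla z\|_2 .
\]
We conclude with $\|z\|_2\le C(e+\|\nabla z\|_2)$ and Young's inequality.
\end{proof}

\subsection{Conclusion}\mbox{}

\head{Step 1: the source term vanishes.}
Let $\lambda_n\to\infty$. The solutions $(\rho,\lambda_nu)(\lambda_n^2t,\lambda_nx)$ have data admissible at scale $1/\lambda_n$, and $\lambda_nw_0(\lambda_n\cdot)\rightharpoonup0$ in $L^2$. By Theorem \ref{thmC}, their velocities converge locally to $\alpha\Theta$. In the original variables, for every $R$,
\[
\frac1t\int_t^{2t}\!\!\int_{B_{R\sqrt t}}|z|^2\longrightarrow0\qquad\text{as }t\to\infty.
\]
The region $|x|\ge R\sqrt t$ contributes at most $CR^{-2}$ to $\int_t^{2t}\!\int\rho|\nabla Z||z|^2$. For every $\eta>0$ we have $|\mu(\rho)-1|\le\eta+C_\eta|\rho-1|$, so $\|(\mu-1)\nabla Z\|_2^2=o(1/t)$. Altogether,
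\begin{equation}\label{h}
\int_t^{2t}h\longrightarrow0 .
\end{equation}

\head{Step 2: decay of the energy.}
Fix $n\ge1$ and let $J=[e^{-n}t,t]$. Below, $o(1)$ refers to $t\to\infty$ with $n$ fixed, and $C$ does not depend on $n$. By \eqref{h}, $\int_Jh=o(1)$. By \eqref{rel}, $\int_J\|\nabla z\|_2^2\le C$ for large $t$. So there is $s\in J\cap\cT$ with $\jb s\|\nabla z(s)\|_2^2\le C/n$.

Let $\kappa=n^{-1/4}$ and $k=\kappa/\sqrt{\jb s}$. We have $\|\Pi_kw_0\|_2=o(1)$, and $M(s)\le C$ by Proposition \ref{p.unif}. The $L^1$ bound in \eqref{Z} gives $\|\Pi_k(\rho z-\rho w)(s)\|_2\le C\kappa$. By Proposition \ref{p.low}, $\|\Pi_k(\rho z)(s)\|_2\le C\kappa+o(1)$. Lemma \ref{l.int} now gives
\[
e(s)\le C\big(\kappa+\kappa^{-1}n^{-1/2}\big)+o(1)\le Cn^{-1/4}+o(1).
\]
By \eqref{rel}, $e(t)^2\le e(s)^2+o(1)$. Since $n$ is arbitrary, $e(t)\to0$. Then \eqref{rel} and \eqref{h} give $\int_t^{2t}\|\nabla z\|_2^2\to0$. \qed

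\section{Proof of the convergence rate, Theorem \ref{thmB}}\label{s5}

Here $0<\beta<\frac12$, and constants may depend on all the data. We argue by contradiction, and first prove the linear counterpart of Proposition \ref{p.uniq}.

\subsection{The linearized problem}
The vorticity equation linearized at $\alpha\Theta$ is
\begin{equation}\label{lin}
\partial_t\bar\omega-\Delta\bar\omega=-\alpha\nabla\cdot g,\qquad g=\bar\omega\,\Theta+G\bar z,\qquad\bar z=H*\bar\omega .
\end{equation}
For $W(\tau,\xi)=e^\tau\bar\omega(e^\tau,e^{\tau/2}\xi)$ it becomes autonomous. It defines a semigroup $T_\alpha$ on the space $X$ with norm $\|W\|_X=\|(1+|\xi|^2)W\|_2$. We use the following result of Gallay and Wayne (\cite[Section 4]{GW}, see also \cite[Section 4]{GG}): for all $\alpha\in\R$ and $\nu<\frac12$,
\begin{equation}\label{GW}
\|T_\alpha(\tau)W\|_X\le C_{\alpha,\nu}\,e^{-\nu\tau}\|W\|_X\qquad\text{if }\tau\ge0\text{ and }\int W=0 .
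\end{equation}

\begin{prop}[linear uniqueness]\label{p.lin}
Let $\bar z$ be divergence free on $(0,1)\times\R^2$, with $\|\bar z(t)\|_2^2+\int_{t/2}^t\|\nabla\bar z\|_2^2\le Ct^{-2\beta}$. Assume that for all divergence-free $\psi\in C_c^\infty(\R^2)$ and almost every $t$,
\begin{equation}\label{linw}
\int\bar z(t)\cdot\psi=\int_0^t\!\!\int\big(\alpha\bar z\otimes\Theta+\alpha\Theta\otimes\bar z-\nabla\bar z\big):\nabla\psi .
\end{equation}
Then $\bar z=0$.
\end{prop}

\begin{proof}
For $t>0$ the vorticity $\bar\omega=\curl\bar z$ is a smooth solution of \eqref{lin}. The $L^2$ estimate for this equation gives $\frac d{dt}\|\bar\omega\|_2\le C\|\bar z\|_2\|\nabla G\|_\infty\le Ct^{-3/2-\beta}$. With the bound on $\int_{t/2}^t\|\nabla\bar z\|_2^2$, this proves the case $m=0$ of
\begin{equation}\label{wt}
\||x|^m\bar\omega(t)\|_2\le Ct^{\frac{m-1}2-\beta},\qquad m=0,1,2.
\end{equation}

Fix $\gamma\in(\beta,\frac12)$ and let $\frac1r=\frac12+\gamma$. By H\"older's inequality, $\|g(s)\|_r\le Cs^{-1-\beta+\gamma}$, which is integrable at $0$. By \eqref{linw}, $|\int\bar\omega(s)\zeta|\le Cs^{1/2-\beta}\|\Delta\zeta\|_2$. We may therefore let the initial time tend to $0$ in Duhamel's formula:
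\[
\bar\omega(t)=-\alpha\int_0^t\nabla G(t-s)*g(s)\,ds .
\]
Let $m\in\{1,2\}$, and suppose that \eqref{wt} holds for $m-1$. Since $|x||\Theta|\le C$, we have $\||x|^mg(s)\|_2\le Cs^{m/2-1-\beta}$. Use $|x|^m\le C(|y|^m+|x-y|^m)$ in the convolution. Young's inequality gives
\[
\||x|^m\bar\omega(t)\|_2\le C\int_0^t\Big((t-s)^{-\frac12}s^{\frac m2-1-\beta}+(t-s)^{\frac{m-1}2-\gamma}s^{-1-\beta+\gamma}\Big)ds\le Ct^{\frac{m-1}2-\beta}.
\]
This proves \eqref{wt}, which says that $\|W(\tau)\|_X\le Ce^{-\beta\tau}$ for $\tau<0$.

The integrable function $\bar\omega(t)$ is the curl of an $L^2$ field, so it has mean zero. Apply \eqref{GW} with $\nu\in(\beta,\frac12)$. We get $\|W(\tau)\|_X\le Ce^{-\nu(\tau-\tau_0)}e^{-\beta\tau_0}$, which tends to $0$ as $\tau_0\to-\infty$.
\end{proof}

\subsection{The nonlinear problem}
As $\mu$ is locally Lipschitz, the last term of $h$ is at most $C\jb t^{-2}$. By \eqref{rel}, it is then enough to show that $\jb t^\beta e(t)$ is bounded. Suppose that it is not. Then there are $t_n\in\cT$, $t_n\to\infty$, such that
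\[
N_n:=\sup_{t\in\cT,\ t\le t_n}\jb t^\beta e(t)\to\infty,\qquad\jb{t_n}^\beta e(t_n)\ge\tfrac12N_n .
\]

\head{Step 1: rescaling.}
Set $\eps_n=t_n^{-1/2}$ and $\delta_n=N_n\eps_n^{2\beta}$. By Theorem \ref{thmA}, $\delta_n\le Ce(t_n)\to0$. Let $\rho^n,u^n,V^n,Z^n$ be obtained from $\rho,u,V,Z$ by the scaling with $\lambda=1/\eps_n$. Define
\[
z^n=\frac{u^n-Z^n}{\delta_n},\qquad m^n=\frac{\rho^nu^n-V^n}{\delta_n},\qquad e_n=\|\sqrt{\rho^n}z^n\|_2 .
\]
We work on $0\le t\le1$ and abbreviate $\hat t=\eps_n^2+t$. By construction,
\begin{equation}\label{norm}
e_n(t)\le\hat t^{-\beta},\qquad e_n(1)\ge\tfrac14,\qquad\eps_n/\delta_n\le N_n^{-1}\hat t^{\frac12-\beta}.
\end{equation}
Inequality \eqref{rel} becomes
\begin{equation}\label{reln}
e_n(t)^2+c\int_s^t\|\nabla z^n\|_2^2\le e_n(s)^2+C\int_s^t\Big(\int\rho^n|\nabla Z^n||z^n|^2+N_n^{-1}\hat\sigma^{-1-2\beta}\Big)d\sigma .
\end{equation}
So the dissipation on each dyadic interval for $\hat t$ is at most $C\hat t^{-2\beta}$. Hence $\int_0^t\|\nabla z^n\|_2\le C\hat t^{1/2-\beta}$.

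By \eqref{Z}, $\|\rho Z-V\|_2\le C\jb t^{-1/2}$. Moreover $\rho_0u_0-V(0)\in L^q$, because $w_0$, $(\rho_0-1)U_1$ and $U_1-V(0)$ belong to $L^q$. After rescaling,
\begin{equation}\label{m}
\|m^n(t)-\rho^nz^n(t)\|_2\le CN_n^{-1}\hat t^{-\beta},\qquad\|m^n(0)\|_q\le CN_n^{-1}.
\end{equation}
Subtract the equation of $V^n$ from \eqref{mom}. For divergence-free $\psi\in H^1$ vanishing on $B_{\eps_n}$, we obtain
\begin{equation}\label{momn}
\int(m^n(t)-m^n(0))\cdot\psi=\int_0^t\!\!\int\big(Q^n-2Dz^n+R^n\big):\nabla\psi .
\end{equation}
Here $Q^n=\rho^n(z^n\otimes Z^n+Z^n\otimes z^n)$ and, with $\mu^n=\mu(\rho^n)$,
\begin{multline*}
R^n=\delta_n\rho^nz^n\otimes z^n-2(\mu^n-1)Dz^n\\
+\delta_n^{-1}\big(\rho^nZ^n\otimes Z^n-V^n\otimes V^n-2\mu^nDZ^n+2DV^n\big).
\end{multline*}
We have $\|Q^n\|_2\le C\hat t^{-1/2-\beta}$. The first two terms of $R^n$ are bounded in $L^1$ by $\delta_n\hat t^{-2\beta}$ and $C\eps_n\|\nabla z^n\|_2$. The third is bounded in $L^2$ by $C\eps_n\delta_n^{-1}\hat t^{-1}\le CN_n^{-1}\hat t^{-1/2-\beta}$. Thus
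\begin{equation}\label{R}
R^n\to0\quad\text{in }L^1(0,1;L^1+L^2).
\end{equation}

\head{Step 2: local convergence.}
Let $I=[\eta,1]$ with $\eta>0$. The sequence $z^n$ is bounded in $L^2(I;H^1)$. For $\psi\in\cD_0$, \eqref{momn} bounds $\int m^n\cdot\psi$ in $H^1(I)$. By \eqref{m} and Lemma \ref{l.comp}, a subsequence of $z^n$ converges in $L^2(I\times B_R)$, for all $\eta$ and $R$, to some $\bar z$.

We pass to the limit in \eqref{momn} using \eqref{m} and \eqref{R}. The interval $(0,\eta)$ contributes $O(\eta^{1/2-\beta})+o(1)$. So $\bar z$ satisfies \eqref{linw} for $\psi\in\cD_0$, and then for all test functions by Lemma \ref{l.cap}. Proposition \ref{p.lin} gives $\bar z=0$.

Since $|Z^n|^2+|\nabla Z^n|\le C(\hat t+|x|^2)^{-1}$, this local convergence and \eqref{norm} imply
\begin{equation}\label{Q}
Q^n\to0\quad\text{in }L^1(0,1;L^2),\qquad\int_{1/2}^1\!\int\rho^n|\nabla Z^n||z^n|^2\to0 .
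\end{equation}

\head{Step 3: global convergence.}
Fix $k\ge1$, and let $\psi=\Pi_k\psi$ with $\|\psi\|_2=1$. Let $\psi^{(j)}$ be as in Lemma \ref{l.cap}, so that $\|\psi^{(j)}\|_{H^1}\le C_kj^{-1/2}$. For $n$ large in terms of $j$, we may use $\psi-\psi^{(j)}$ in \eqref{momn}. This field is bounded in $H^1\cap W^{1,\infty}$ by a constant depending only on $k$ and $j$. Also
\[
\Big|\int2Dz^n:\nabla\psi\Big|=\Big|\int z^n\cdot\Delta\psi\Big|\le k^2\|\Pi_kz^n\|_2 .
\]
By \eqref{m}, \eqref{R} and \eqref{Q}, for almost every $t$,
\[
\|\Pi_km^n(t)\|_2\le k^2\int_0^t\|\Pi_kz^n\|_2+C_kj^{-1/2}t^{-\beta}+o(1)\qquad(n\to\infty).
\]
Next, $\|\Pi_k((\rho^n-1)z^n)\|_2\le Ck\eps_n\|z^n\|_2$. With Lemma \ref{l.int} and \eqref{m}, this shows that $\Pi_k(z^n-m^n)\to0$ in $L^1(0,1;L^2)$.

Let $y(t)=\limsup_n\|\Pi_km^n(t)\|_2$, and note that $\|m^n(t)\|_2\le Ct^{-\beta}$. Let $n\to\infty$, using Fatou's lemma, and then $j\to\infty$. We get $y(t)\le k^2\int_0^ty$, so $y=0$ almost everywhere.

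By Lemma \ref{l.int}, \eqref{m} and dominated convergence, $\limsup_n\int_{1/2}^1e_n^2\le Ck^{-2}$. Since $k$ is arbitrary, $\int_{1/2}^1e_n^2\to0$. Finally, \eqref{reln} and \eqref{Q} give $e_n(1)^2\le e_n(s)^2+o(1)$, uniformly for almost every $s\in(\frac12,1)$. Hence $e_n(1)\to0$, which contradicts \eqref{norm}. \qed

\section{Proof of Corollary \ref{corD}}\label{s6}

It remains to pass from time averages of the gradient to pointwise bounds. Let $A$ be the Stokes operator in $\Omega$. The estimate $\|e^{-sA}f\|_\infty\le Cs^{-1/2}\|f\|_2$ holds in the plane, and in exterior domains by \cite{DS}. Insert it in $z=e^{-sA}z+\int_0^se^{-\sigma A}Az\,d\sigma$ and optimize in $s$. This gives $\|z\|_\infty^2\le C\|z\|_2\|Az\|_2$.

Let $t\ge1$, $Y=Z-V$ and $\mathcal N=z\cdot\nabla z+Z\cdot\nabla z+z\cdot\nabla Z$. In $\Omega$, up to a gradient,
\[
\partial_tz-\Delta(z+Y)=-\mathcal N-\partial_tY,\qquad z+Y=u-V .
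\]
Set $y=\|\nabla(u-V)\|_2^2+t^{-2}$, so that $\|\nabla z\|_2^2\le Cy$. Testing with $\partial_tz$ and using \eqref{Z}, we get
\[
y'+\|\partial_tz\|_2^2\le C\|\mathcal N\|_2^2+Ct^{-1}y .
\]
Since $\|z\|_2\le C$, we also have
\[
\|\mathcal N\|_2^2\le C\big(\|Az\|_2\,y+t^{-1}y+t^{-2}\|z\|_2^2\big),\qquad\|Az\|_2\le\|\partial_tz\|_2+\|\mathcal N\|_2+Ct^{-1}.
\]
By Young's inequality, $y'\le C(y+t^{-1})y+Ct^{-2}\|z\|_2^2$.

For $t\ge2$ we have $\int_{t/2}^ty\le C$. Apply Gronwall's lemma from a time in $[t/2,t]$ at which $y$ is at most its average. We obtain
\[
t\,y(t)\le C\Big(\int_{t/2}^ty+\sup_{[t/2,t]}\|z\|_2^2\Big).
\]
The right-hand side tends to $0$ by Theorem \ref{thmA}, and is $O(t^{-2\beta})$ under the assumptions of Theorem \ref{thmB}. Since $\|\nabla(V-\alpha\Theta)\|_2\le Ct^{-3/2}$, this proves the gradient estimate. The $L^p$ estimate follows from the Gagliardo--Nirenberg inequality. \qed

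\appendix
\section{Auxiliary inequalities and lemmas}\label{app}

The second inequality in the next lemma is the vacuum-bubble inequality of \cite[Appendix A]{PT}.

\begin{lem}[interpolation with vacuum]\label{l.int}
There is an absolute constant $c_0$ with the following property. Let $0\le\rho\le K$, $\|\rho-1\|_2\le K\eps$ and $0<k\le c_0/(K\eps)$. Then every divergence-free $z\in H^1(\R^2)$ satisfies
\[
\|z\|_2\le2\|\Pi_k(\rho z)\|_2+2k^{-1}\|\nabla z\|_2,\qquad\|z\|_2\le C_K\big(\|\sqrt\rho\,z\|_2+\eps\|\nabla z\|_2\big).
\]
\end{lem}

\begin{proof}
Write $z=\Pi_k(\rho z)+\Pi_k((1-\rho)z)+(z-\Pi_kz)$. The second term has norm at most $Ck\|(1-\rho)z\|_1\le CkK\eps\|z\|_2\le\frac12\|z\|_2$. The third has norm at most $k^{-1}\|\nabla z\|_2$. For the second inequality take $k=c_0/(K\eps)$.
\end{proof}

\begin{lem}[logarithmic cut-off]\label{l.cap}
Let $\psi\in W^{1,\infty}(\R^2)$ be smooth and divergence free, and let $j\ge1$. There is a divergence-free $\psi^{(j)}\in C_c^\infty(B_1)$, equal to $\psi$ on $B_{e^{-2j}}$, with
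\[
\|\psi^{(j)}\|_{H^1}\le Cj^{-1/2}\|\psi\|_{W^{1,\infty}},\qquad\|\psi^{(j)}\|_{W^{1,\infty}}\le C_j\|\psi\|_{W^{1,\infty}} .
\]
\end{lem}

\begin{proof}
Write $\psi=\nabla^\perp\zeta$ with $\zeta(0)=0$. Set $\theta_j(x)=\chi(j^{-1}\ln(1/|x|))$ and $\psi^{(j)}=\nabla^\perp(\theta_j\zeta)$. The function $\theta_j$ vanishes for $|x|\ge e^{-j}$, and its derivatives are supported in $\{e^{-2j}\le|x|\le e^{-j}\}$. There $|\nabla\theta_j|+|x||\nabla^2\theta_j|\le C/(j|x|)$, and this bound has $L^2$ norm $Cj^{-1/2}$ on the annulus. Since $|\zeta|\le|x|\|\psi\|_\infty$, both estimates follow.
\end{proof}

\begin{lem}[compactness]\label{l.comp}
Let $z^n$ be divergence free, with $z^n\rightharpoonup z$ weakly in $L^2(I;H^1(\R^2))$. Suppose that $\int z^n\cdot\psi$ is relatively compact in $L^2(I)$ for each $\psi\in\cD_0$. Then $z^n\to z$ in $L^2(I\times B_R)$ for every $R$.
\end{lem}

\begin{proof}
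By Lemma \ref{l.cap}, some sequence $(\psi_i)$ in $\cD_0$ is dense in $L^2_\sigma(\R^2)$. For each $\eta>0$ there is $m$ such that all divergence-free $f\in H^1$ satisfy
\[
\|f\|_{L^2(B_R)}\le\eta\|f\|_{H^1}+m\sum_{i\le m}\Big|\int f\cdot\psi_i\Big| .
\]
Otherwise we would find a sequence, bounded in $H^1$ and normalized in $L^2(B_R)$, that converges weakly to $0$. This contradicts Rellich's theorem. Now apply the inequality to $z^n-z$ and take the norm in $L^2(I)$.
\end{proof}

\begin{lem}[change of reference field]\label{l.ref}
A Leray solution satisfies \eqref{en} for every $U=U_\eps+\Psi$ with $\Psi\in C^1([s,t];\cV\cap W^{1,\infty})$.
\end{lem}

\begin{proof}
Let $w=u-U_\eps$ and $D_t=\partial_t+u\cdot\nabla$. The momentum and continuity equations give
\begin{align*}
\frac d{dt}\int\rho w\cdot\Psi&=\int\big(\rho w\cdot D_t\Psi-2\mu Du:D\Psi-\rho D_tU_\eps\cdot\Psi\big),\\
\frac12\frac d{dt}\int\rho|\Psi|^2&=\int\rho\Psi\cdot D_t\Psi .
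\end{align*}
Integrate in time. Subtract the first identity from \eqref{en} for $U_\eps$, and add the second.
\end{proof}

\begin{lem}[energy equality]\label{l.eq}
Let $(\rho,u)$ be a weak solution with $\rho$ bounded from below by a positive constant. Then \eqref{en} holds with equality for all $0<s<t$ in a set of full measure.
\end{lem}

\begin{proof}
By Ladyzhenskaya's inequality, $w=u-U_\eps$ and $u$ belong to $L^4_{\rm loc}([0,\infty);L^4)$. For $\psi\in\cV$ we have $\frac d{dt}\int\rho w\cdot\psi=\jb{f,\psi}$, where
\[
\jb{f,\psi}=\int\big(\rho w\cdot(u\cdot\nabla\psi)-2\mu Du:D\psi-\rho(u\cdot\nabla U_\eps)\cdot\psi\big),
\]
and $f\in L^2_{\rm loc}([0,\infty);\cV')$. Let the indices $1,2$ denote values at times $t$ and $t+h$. Then
\[
\rho_2|w_2|^2-\rho_1|w_1|^2=(\rho_2w_2-\rho_1w_1)\cdot(w_1+w_2)-(\rho_2-\rho_1)\,w_1\cdot w_2 .
\]
Testing the momentum equation with $w_1+w_2$ and the continuity equation with $w_1\cdot w_2$, we get for almost every $t$
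\[
\frac1h\Big[\int\rho|w|^2\Big]_t^{t+h}=\Big\langle\frac1h\int_t^{t+h}f,\ w_1+w_2\Big\rangle-\int\Big(\frac1h\int_t^{t+h}\rho u\Big)\cdot\nabla(w_1\cdot w_2).
\]
As $h\to0$, the two averages converge in $L^2_t\cV'$ and $L^4_{t,x}$ respectively. Meanwhile $w_1+w_2\to2w$ in $L^2_t\cV$, and $\nabla(w_1\cdot w_2)\to\nabla|w|^2$ in $L^{4/3}_{t,x}$, locally in time. Hence $\frac d{dt}\int\rho|w|^2=2\jb{f,w}-\int\rho u\cdot\nabla|w|^2$. The convective terms cancel, which proves the claim.
\end{proof}

\end{document}
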